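\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{conv}[theorem]{Convention and notation}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Kw}{\mathbb{H}}
\newcommand{\kk}{\Bbbk}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\reg}{\mathcal{R}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\sgn}{\operatorname{sgn}}
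\setlist[enumerate,1]{label={\upshape(\arabic*)}}

\begin{document}
\title{Serre's problem in real algebraic and regulous geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every algebraic vector bundle on $\R^d$, in the sense of real algebraic geometry, is algebraically trivial. More generally, algebraic and regulous vector bundles are homotopy invariant over every affine base, however singular. The corresponding statement on projective modules holds over every commutative ring, once all elements $1+a_1^2+\dots+a_l^2$ are inverted. We also compare regulous and topological vector bundles on noncompact varieties. They agree, as regards both existence and uniqueness, up to a power of $2$ that depends only on the dimension.
\end{abstract}

\maketitle

\section*{Introduction}

In \cite{KZ}, Kucharz and Zieli\'nski developed the theory of \textit{regulous vector bundles} and identified them with the stratified-algebraic vector bundles of Kucharz and Kurdyka \cite{KK}. Their comparison with topological vector bundles requires a compact base, as does the older comparison for algebraic vector bundles \cite[Chapter 12]{BCR}. Both rest on the Weierstrass approximation theorem. Our goal is to understand vector bundles when the base is not compact.

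The first case is that of $\R^d$. By the theorem of Quillen \cite{Q} and Suslin \cite{Su}, finitely generated projective modules over a polynomial ring over a field are free. The regular functions of real algebraic geometry, however, are quotients of polynomials whose denominators have no real zeros, and freeness of projective modules is not inherited by localizations. Serre's problem thus arises anew: \textit{is every algebraic vector bundle on $\R^d$ algebraically trivial?} Such bundles were studied by Bhatwadekar, Ischebeck, Ojanguren and Schabh\"user \cite{BIOS}. The case $d=3$ follows from a theorem of Ojanguren and Parimala \cite{OP}, later generalized by Keshari \cite{Ke}. As far as we know, the question has been settled only in low dimensions or under restrictions on the rank.

After some preparation in Section 1, we answer it affirmatively in Section 2. The main result is Theorem \ref{main}: for any affine real algebraic (resp.\ regulous) variety $X$, every algebraic (resp.\ regulous) vector bundle on $X\times\R^d$ is induced from $X$. The variety may be singular, and the bundles may be real, complex or quaternionic. In Theorem \ref{rings} we deduce that, for \textit{every} commutative ring $A$, finitely generated projective modules over the localization of $A[t_1,\dots,t_d]$ at all elements $1+a_1^2+\dots+a_l^2$ are extended from the analogous localization of $A$.

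In Sections 3 and 4 we study the compactification $X^+$ of $X$ defined by bounded regulous functions. We show that in degrees at least $2$ it has the cohomology of $X$, up to $2$-torsion of bounded exponent. This leads in Section 5 to our second main result, Theorem \ref{oka}. On any affine regulous variety, the sum of $2^k$ copies of a topological vector bundle of constant rank admits a regulous structure. Moreover, two topologically isomorphic regulous or algebraic vector bundles become isomorphic in their own category after taking $2^k$ copies. Here $k$ depends only on the dimension, and it cannot be taken to be $0$. For compact real algebraic varieties, the existence of a regulous multiple was conjectured in \cite{Ku} and proved up to dimension $8$ in \cite{KK2}. Corollary \ref{finite} shows that a topological vector bundle of large rank on a nonsingular variety has only finitely many algebraic structures.

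Several of our tools have earlier models. Induction over strata with rational cutoff functions is standard in regulous geometry \cite{FR,KN,KZ}. The proof of Proposition \ref{key} compares a trivialization at two nearby values of the parameter, as Quillen's patching argument does. The space $X^+$ is an analogue of the space of real places of a field \cite{Sch}. The use of sign functions in Section 4 is in the spirit of the theorems of Mah\'e \cite{Ma} and Brumfiel \cite{Br} on Witt rings, which also hold up to powers of $2$.

The zero set of a function $f$ is denoted by $\sZ(f)$, and $n\xi$ stands for the direct sum of $n$ copies of a vector bundle $\xi$.

\section{Regular and regulous functions}

Topological terms refer to the Euclidean topology unless the Zariski topology is mentioned. We identify an \textit{affine real algebraic variety} with an algebraic subset of some $\R^m$. We identify an \textit{affine regulous variety} with a closed subset $X\subset\R^m$ that is a finite union of Zariski locally closed sets. A function on $X$ is \textit{regular} if it is a quotient $p/q$ of polynomials, with $q$ nowhere zero on $X$. It is \textit{regulous} if it is continuous and is regular on each member of a finite partition of $X$ into Zariski locally closed sets.

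Let $g$ be a polynomial. Then $X\setminus\sZ(g)$ is isomorphic to an affine regulous variety, and every regulous function on $X\cap\sZ(g)$ has a regulous extension to $X$; see \cite[Propositions 3.3 and 2.8]{KZ} and \cite{KN}. A regular function $p/q$ on $X\cap\sZ(g)$ has the regular extension $pq/(q^2+g^2)$.

Let $\F$ be $\R$, $\C$ or $\Kw$. Matrices act on columns from the left, scalars act from the right, and $\|\cdot\|$ is the operator norm. A \textit{projector} on a space is a continuous map $P$ from that space into some $\Mat_n(\F)$ with $P^2=P=P^*$. We write $\xi_P$ for the vector bundle with fibers $\im P(x)$. Up to isomorphism, the regulous $\F$-vector bundles on $X$ are the $\xi_P$ with $P$ regulous \cite[Theorem 4.14]{KZ}. The algebraic $\F$-vector bundles, called strongly algebraic in \cite{BIOS}, are the $\xi_P$ with $P$ regular. They correspond to finitely generated projective modules over the ring $\reg(X,\F)$ of regular $\F$-valued functions \cite[Chapters 12 and 13]{BCR}.

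In either category, a morphism $\xi_P\to\xi_Q$ is a matrix $\varphi=Q\varphi P$ with entries of the appropriate kind. If $\varphi$ is injective on every fiber, we put
\begin{equation}\label{dagger}
\varphi^\dagger=(\varphi^*\varphi+I-P)^{-1}\varphi^*.
\end{equation}
Then $\varphi^\dagger\varphi=P$, and $\varphi\varphi^\dagger$ is the projector onto the image of $\varphi$. In particular, a bijective morphism is an isomorphism.

Applying \cite[Proposition 2.6.2]{BCR} to $1/\varepsilon$, one obtains the following.

\begin{lemma}\label{minorant}
Let $\varepsilon$ be a positive continuous semialgebraic function on a closed semialgebraic set $C\subset\R^m$. Then there is a function $\delta(x)=c(1+|x|^2)^{-N}$, with $c>0$ rational and $N\geq0$ an integer, such that $\delta<\varepsilon$ on $C$. \qed
\end{lemma}

\begin{notation}\label{generic}
Let $\kk$ be $\Q$ or $\R$; by default $\kk=\R$. Give $X$ the Noetherian topology whose closed sets are defined by polynomials over $\kk$. If $X\neq\emptyset$, we can choose a polynomial $g$ over $\kk$ such that $U=X\setminus\sZ(g)$ is nonempty and irreducible in this topology. We put $Z=X\cap\sZ(g)$. The functions $p/g^j$ on $U$, with $p$ a polynomial over $\kk$, form a domain $\kk[U]$.

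To \textit{shrink} $U$ is to multiply $g$ by a polynomial over $\kk$ that is not identically zero on $U$. This does not change the fraction field of $\kk[U]$. Any given regulous function belongs to $\R[U]$ after shrinking. In a proof by \textit{induction on $X$}, the assertion is assumed for proper closed subsets such as $Z$.
\end{notation}

\begin{prop}\label{approx}
Let $f$ be a regulous function on an affine regulous variety $X$, and let $\varepsilon$ be a positive continuous semialgebraic function on $X$. Then there is a regular function $h$ on $X$ with $|f-h|<\varepsilon$.
\end{prop}

\begin{proof}
Dividing $f$ by the function supplied by Lemma \ref{minorant}, we may assume that $\varepsilon=1$. We use induction on $X$, and choose $g$ so that $f|_U\in\R[U]$. After subtracting a regular function from $f$, we may assume that $|f|<1$ on $Z$. The function $g^{2j}f$ is regular on $X$ for some $j\geq1$. The closed set $C=\{|f|\geq1\}$ does not meet $Z$, so there is a positive regular function $\delta$ with $\delta<g^{2j}/|f|$ on $C$. Put $h=g^{2j}f/(g^{2j}+\delta)$. Then $|f-h|=|f|\delta/(g^{2j}+\delta)$, which is less than $1$ both on $C$ and outside $C$.
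\end{proof}

\begin{cor}\label{regiso}
If two algebraic $\F$-vector bundles on an affine real algebraic variety are isomorphic as regulous bundles, then they are algebraically isomorphic.
\end{cor}

\begin{proof}
Let $\varphi\colon\xi_P\to\xi_Q$ be a regulous isomorphism, with $P$ and $Q$ regular. Choose a regular matrix $h$ with $\|h-\varphi\|<(1+\|\varphi^\dagger\|)^{-1}$. Then $QhP$ is a bijective algebraic morphism.
\end{proof}

\section{Homotopy invariance}

\begin{conv}
Up to Theorem \ref{main}, we treat two situations together.
\begin{enumerate}[label=\upshape(\alph*)]
\item $X$ is an affine regulous variety and $\kk=\R$. We call a function \textit{admissible} if it is regulous.
\item $X\subset\R^m$ is the zero set of polynomials over $\kk$, where $\kk=\Q$ or $\kk=\R$. We call a function \textit{admissible} if it is a quotient of polynomials over $\kk$ with nowhere zero denominator.
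\end{enumerate}
Let $\F_\kk$ be the $\kk$-span of the standard real basis of $\F$. A matrix over $\F$ is admissible if its coordinates in this basis are. Admissible maps are closed under composition and under the operation \eqref{dagger}, and admissible functions extend from $Z\times\R$ to $X\times\R$.
\end{conv}

\begin{lemma}\label{frame}
Let $P\colon X\times\R\to\Mat_n(\F)$ be an admissible projector, where $X\neq\emptyset$. After shrinking $U$, there exist an $n\times r$ matrix $\alpha$ and an $r\times n$ matrix $\beta$ over $\kk[U][t]\otimes_\kk\F_\kk$ such that $\beta\alpha=I$ and
$$\im\alpha(x,t)=\im P(x,t)\quad\text{for all }(x,t)\in U\times\R.$$
\end{lemma}

\begin{proof}
There is a nonzero $q\in\kk[U][t]$ such that $qP$ has entries in $\kk[U][t]\otimes\F_\kk$. This is clear in case (b). In case (a), $P$ is regular on a nonempty Zariski open subset of the irreducible set $U\times\R$. We then take a common denominator and multiply it by a nonzero polynomial function vanishing outside that subset.

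The fraction field $K$ of $\kk[U]$ is formally real, since $\kk[U]$ consists of real-valued functions. Hence $\Delta=K\otimes\F_\kk$ is a division ring. The Euclidean algorithm in $\Delta[t]$ gives $S\in\GL_n(\Delta[t])$ such that $S\cdot qP$ is in row echelon form, say with $r$ nonzero rows. We shrink $U$ so that $S$ and $S^{-1}$ have entries in $\kk[U][t]\otimes\F_\kk$, and so that the leading coefficients of $q$ and of the $r$ pivots vanish nowhere on $U$.

For fixed $x\in U$, the matrix $S(x,t)$ then maps $\im P(x,t)$ onto $\F^r\times\{0\}$ for all but finitely many $t$. By continuity, it does so for all $t$. Let $\alpha$ consist of the first $r$ columns of $S^{-1}$, and $\beta$ of the first $r$ rows of $S$.
\end{proof}

The next argument joins a trivialization over $Z$ to the one just found over $U$. The first survives only near $Z$ or for small $t$, and the second has poles along $Z$. We follow the first up to a variable time $\tau$, and the second from $\tau$ to $t$.

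\begin{prop}\label{key}
Let $P$ be an admissible projector on $X\times\R$, and put $P_0(x,t)=P(x,0)$. Then there is an admissible isomorphism $\Phi\colon\xi_{P_0}\to\xi_P$ with $\Phi(x,0)=P(x,0)$ for all $x\in X$.
\end{prop}

\begin{proof}
We use induction on $X$, the case $X=\emptyset$ being trivial. Take $g$, $U$, $Z$, $\alpha$, $\beta$ as in Lemma \ref{frame}. The induction hypothesis gives an isomorphism over $Z\times\R$. Extend it to an admissible matrix $h$ on $X\times\R$, and put
$$\psi(x,t)=P(x,t)\bigl(h(x,t)-h(x,0)+P(x,0)\bigr)P(x,0).$$
This is a morphism $\xi_{P_0}\to\xi_P$ with $\psi(x,0)=P(x,0)$. It is bijective on the fiber over $(x,t)$ whenever $g(x)=0$ or $t=0$. The set
$$C=\{(x,t,s)\in X\times\R\times[0,1]:\psi\text{ is not bijective on the fiber over }(x,st)\}$$
is closed and semialgebraic, and $sg(x)\neq0$ at each of its points.

The entries of $\alpha$ and $\beta$ are polynomials in $t$. Hence there are an integer $j\geq1$ and a polynomial matrix $\Theta$ with coefficients in $\F_\kk$ such that
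\begin{equation}\label{diff}
\bigl(\alpha(x,t)-\alpha(x,\tau)\bigr)\beta(x,\tau)=\frac{t-\tau}{g(x)^j}\,\Theta(x,t,\tau)
\end{equation}
for all $(x,t,\tau)\in U\times\R^2$. By Lemma \ref{minorant}, there is a function
$$\delta(x,t)=c(2+|x|^2+t^2)^{-N},$$
with $c>0$ rational, such that $\delta(x,t)<sg(x)^{2j}$ for $(x,t,s)\in C$. Define admissible functions on $X\times\R$ by
$$\sigma=\frac{\delta}{\delta+g^{2j}},\qquad\tau=\sigma t.$$
We have $0<\sigma\leq1$ and $\sigma g^{2j}<\delta$, so the point $(x,t,\sigma(x,t))$ never lies in $C$. Thus, for every $(x,t)\in X\times\R$, the matrix $\psi(x,\tau)$ maps $\im P(x,0)$ bijectively onto $\im P(x,\tau)$.

Consider the admissible matrix
$$\Phi(x,t)=\Bigl(I+\frac{t\,g^j}{\delta+g^{2j}}\,\Theta(x,t,\tau)\Bigr)\psi(x,\tau).$$
If $x\in Z$, then $\tau=t$ and $\Phi(x,t)=\psi(x,t)$. Suppose that $x\in U$. Since $t-\tau=tg^{2j}/(\delta+g^{2j})$, formula \eqref{diff} shows that the first factor of $\Phi$ equals
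$$I-\alpha(x,\tau)\beta(x,\tau)+\alpha(x,t)\beta(x,\tau).$$
On $\im P(x,\tau)=\im\alpha(x,\tau)$ this coincides with $\alpha(x,t)\beta(x,\tau)$, which is a bijection onto $\im P(x,t)$. In both cases, $\Phi(x,t)$ maps $\im P(x,0)$ bijectively onto $\im P(x,t)$. Finally, $\Phi=\Phi P_0$ and $\Phi(x,0)=\psi(x,0)=P(x,0)$.
\end{proof}

Applying Proposition \ref{key} $d$ times, we obtain the first main result.

\begin{theorem}\label{main}
Let $X$ be an affine real algebraic (resp.\ affine regulous) variety. Every algebraic (resp.\ regulous) $\F$-vector bundle on $X\times\R^d$ is isomorphic, in the same category, to the pullback of its restriction to $X\times\{0\}$. In particular, all algebraic and all regulous $\F$-vector bundles on $\R^d$ are trivial. \qed
\end{theorem}

For example, every regular map $\R^d\to\R^n\setminus\{0\}$ is the first column of a regular map $\R^d\to\GL_n(\R)$.

\begin{cor}
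All algebraic and all regulous $\F$-vector bundles on $\R^d\times(\R\setminus\{0\})^s$ are trivial.
\end{cor}

\begin{proof}
By Corollary \ref{regiso} and Theorem \ref{main}, it is enough to consider a regulous bundle $\xi$ on $T_s=(\R\setminus\{0\})^s$. We use induction on $s$ and a change of variables familiar from the case of Laurent polynomial rings \cite{Sw}. Write the points of $T_s$ as $(y,t)$, with $y\in T_{s-1}$.

By Lemma \ref{frame}, applied to the pullback of $\xi$ to $T_s\times\R$, the bundle $\xi$ is trivial outside $\sZ(f)$ for some nonzero Laurent polynomial $f$. After a substitution $y_i\mapsto y_it^{N_i}$, distinct monomials of $f$ have distinct degrees in $t$. Dividing by the lowest term, we may assume that $f$ is regular on $T_{s-1}\times\R$ and that $f(y,0)=1$. Then $T_s$ and $\{f\neq0\}$ cover $T_{s-1}\times\R$. Gluing $\xi$ to a trivial bundle on $\{f\neq0\}$, as in \cite[Proposition 4.6]{KZ}, we extend $\xi$ to $T_{s-1}\times\R$. The extension is trivial by Theorem \ref{main} and the induction hypothesis.
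\end{proof}

Theorem \ref{main} also gives a homotopy classification of vector bundles.

\begin{cor}
Let $P,Q\colon X\to\Mat_n(\F)$ be regular (resp.\ regulous) projectors on an affine real algebraic (resp.\ regulous) variety. Then the following conditions are equivalent:
\begin{enumerate}[label=\upshape(\alph*)]
\item $\xi_P$ and $\xi_Q$ are isomorphic as algebraic (resp.\ regulous) bundles.
\item There is a regular (resp.\ regulous) projector $X\times\R\to\Mat_{2n}(\F)$ equal to $P\oplus0$ at $t=0$ and to $Q\oplus0$ at $t=1$.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem \ref{main}, (b) implies (a). Conversely, given an isomorphism $\varphi\colon\xi_P\to\xi_Q$, take the projector onto the image of the injective morphism
$$v\mapsto\bigl((1-t)v+t\varphi v,\ t(1-t)v\bigr).\qedhere$$
\end{proof}

For a commutative ring $A$, let $A^{\mathrm r}$ denote its localization at the multiplicative set of all elements $1+a_1^2+\dots+a_l^2$.

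\begin{theorem}\label{rings}
For every commutative ring $A$, every finitely generated projective module over $A[t_1,\dots,t_d]^{\mathrm r}$ is extended from $A^{\mathrm r}$. If $A$ is a field, every such module is free.
\end{theorem}

\begin{proof}
The functor $A\mapsto A^{\mathrm r}$ commutes with filtered colimits, and $A^{\mathrm r}=(A\otimes\Q)^{\mathrm r}$. We may therefore assume that $A=\Q[x_1,\dots,x_m]/J$. Let $X\subset\R^m$ be the zero set of $J$. Put $B=A[t_1,\dots,t_d]$, and let $\bar B$ be the ring of admissible functions on $X\times\R^d$ in situation (b), with $\kk=\Q$.

Suppose that $f\in B$ has no zero on $X\times\R^d$. By the Tarski--Seidenberg principle, $B/(f)$ has no homomorphism into a real closed field. Hence $-1$ is a sum of squares in $B/(f)$ by \cite[Theorem 4.3.7]{BCR}, and $f$ is invertible in $B^{\mathrm r}$. It follows that $B^{\mathrm r}\to\bar B$ is surjective and that its kernel lies in the Jacobson radical. Consequently, two finitely generated projective $B^{\mathrm r}$-modules are isomorphic as soon as they become isomorphic over $\bar B$.

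Let $L$ be such a module, and let $L_0=L/(t_1,\dots,t_d)L$, which is a projective $A^{\mathrm r}$-module. Then $L\otimes\bar B$ is the image of an idempotent matrix $e$, and hence of the admissible projector $e(e+e^*-I)^{-1}$. The inverse exists because $(e+e^*-I)^2=I+(e-e^*)^*(e-e^*)$. By Proposition \ref{key}, the modules $L$ and $L_0\otimes_{A^{\mathrm r}}B^{\mathrm r}$ become isomorphic over $\bar B$, as required.
\end{proof}

\begin{remark}
For a real closed field $R$, the ring $R[t_1,\dots,t_d]^{\mathrm r}$ is the ring of regular functions on $R^d$. Theorem \ref{rings} thus solves Serre's problem for regular functions over every real closed field.

Neither theorem holds in this generality for polynomial rings. If $A$ is the coordinate ring of a cusp, then $A[t]$ has invertible modules that are not extended. The ring $\Kw[t_1,t_2]$ has projective modules that are not free \cite{OS}. Theorem \ref{main} also fails for pre-algebraic vector bundles \cite[Example 12.1.5]{BCR}.
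\end{remark}

\section{The regulous compactification}

Let $X\subset\R^m$ be an affine regulous variety, and let $\sB(X)$ be its ring of bounded regulous functions. We define $X^+$ to be the closure of the image of the evaluation map $X\to\R^{\sB(X)}$. This is a compact Hausdorff space, to which every element of $\sB(X)$ extends continuously. By the Stone--Weierstrass theorem, $\sB(X)$ is uniformly dense in the ring of continuous functions on $X^+$. By Proposition \ref{approx}, so is the ring of bounded regular functions. A regulous map $\pi\colon Y\to X$ extends to a continuous map $\pi^+\colon Y^+\to X^+$.

Put $\rho=(1+|x|^2)^{-1}$. Let $b$ range over the finite sets of bounded regular functions on $X$ that contain $\rho,\rho x_1,\dots,\rho x_m$. Each $b$ embeds $X$ in $\R^b$. The closure $X_b$ of the image is a compact semialgebraic set of dimension $\dim X$, and $X$ is its open subset $\{\rho>0\}$. Since bounded regular functions separate the points of $X^+$, we have
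\begin{equation}\label{limit}
X^+=\varprojlim X_b.
\end{equation}
In particular, $X$ is open and dense in $X^+$.

In the rest of the paper, $g$ is a polynomial, $Z=X\cap\sZ(g)$ and $U=X\setminus Z$; we no longer require $U$ to be irreducible. If $F$ is a regulous extension of $f\in\sB(Z)$ to $X$, then the bounded functions $F/(1+\varepsilon F^2)$ converge uniformly to $f$ on $Z$ as $\varepsilon\to0^+$. Hence $Z^+\to X^+$ is injective, and we identify $Z^+$ with the closure of $Z$ in $X^+$.

\begin{lemma}\label{excision}
Let $\pi\colon Y\to X$ be a proper regulous map of affine regulous varieties, and put $E=\pi^{-1}(Z)$. Assume that $\pi$ restricts to a regulous isomorphism $Y\setminus E\to U$. Then $\pi^+$ maps $Y^+\setminus E^+$ homeomorphically onto $X^+\setminus Z^+$.
\end{lemma}

\begin{proof}
We first show that for $a\in X^+\setminus Z^+$ there is $\varphi\in\sB(X)$ with $\varphi|_Z=0$ and $\varphi(a)\neq0$. Choose $f\in\sB(X)$ with $f(a)>1$ and $f<1$ on $Z$. The closed set $C=\{x\in X:f(x)\geq1\}$ misses $Z$ and has $a$ in its closure. Take $\delta<g^2$ on $C$ as in Lemma \ref{minorant}, and put $\varphi=g^2/(g^2+\delta)$.

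The same argument applies to $(Y,E)$, with $g\circ\pi$ in place of $g$. By properness, any element of $\sB(Y)$ vanishing on $E$ is the pullback of an element of $\sB(X)$ vanishing on $Z$. Therefore $(\pi^+)^{-1}(Z^+)=E^+$.

Let $a$ and $\varphi$ be as above. The point $a$ lies in the closure of $U$, and hence in the image of $\pi^+$. For $h\in\sB(Y)$, the function $(\varphi\circ\pi)h$ is a pullback from $X$, so $h$ is constant on $(\pi^+)^{-1}(a)$. This fiber is thus a single point. Since $\pi^+$ is a closed map, the assertion follows.
\end{proof}

A regulous projector $P$ on $X$ is bounded, so it defines a vector bundle $\xi_P^+$ on $X^+$. We call a topological $\F$-vector bundle on $X^+$ \textit{regulous} if it is isomorphic to some $\xi_P^+$.

\begin{lemma}\label{plusiso}
Let $P$ and $Q$ be regulous projectors on $X$. If $\xi_P^+$ and $\xi_Q^+$ are topologically isomorphic, then $\xi_P$ and $\xi_Q$ are isomorphic as regulous bundles.
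\end{lemma}

\begin{proof}
If a matrix $h$ with bounded regulous entries is sufficiently close on $X^+$ to an isomorphism, then $QhP$ is a bijective morphism.
\end{proof}

The following is a counterpart of \cite[Lemma 6.7]{KZ} for $X^+$.

\begin{prop}\label{glue}
Let $\eta$ be a topological $\F$-vector bundle of constant rank $r$ on $X^+$. If $\eta|_{Z^+}$ is regulous and the pullback of $\eta$ to $U^+$ is trivial, then $\eta$ is regulous.
\end{prop}

\begin{proof}
Write $\eta=\xi_P$, where $P\colon X^+\to\Mat_n(\F)$ is a projector, and fix a small $\varepsilon>0$. There are a regulous projector $P_1$ on $Z$ and an isomorphism $\xi_{P_1}^+\to\eta|_{Z^+}$. Approximate this isomorphism by a regulous matrix $\varphi=\varphi P_1$. By \eqref{dagger}, we obtain a regulous projector $Q_0=\varphi\varphi^\dagger$ of rank $r$ with $\|Q_0-P\|<\varepsilon$ on $Z$.

Next we extend $Q_0$ to a regulous matrix close to $P$. Choose a regulous matrix $H_0$ with $\|H_0-P\|<\varepsilon$ on $X$, and a regulous extension $G$ of $Q_0-H_0|_Z$ to $X$. The closed set $\{\|G\|\geq2\varepsilon\}$ misses $Z$. Choose $\delta<\varepsilon g^2/\|G\|$ on this set by Lemma \ref{minorant}, and put
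$$H=H_0+\frac{\delta}{\delta+g^2}\,G.$$
Then $H|_Z=Q_0$ and $\|H-P\|<3\varepsilon$ on $X$.

The pullback of $\eta$ to $U^+$ has an orthonormal frame, which we regard as a continuous $n\times r$ matrix $v_0$. Choose a regulous matrix $v$ on $U$ with $\|v-v_0\|<\varepsilon$, and put $u=Hv$. Since $Pv_0=v_0$, we have $\|u-v_0\|<5\varepsilon$. Define
$$Q=u(u^*u)^{-1}u^*\text{ on }U\quad\text{and}\quad Q=Q_0\text{ on }Z.$$
For $\varepsilon$ small, $Q$ is well defined and $\|Q-P\|\leq1/2$ on $X$.

We claim that $Q$ is continuous. Suppose that points $x_i\in U$ converge to $z\in Z$. Passing to a subsequence, we may assume that $v(x_i)$ has a limit $v_\infty$. Then $u(x_i)$ converges to $Q_0(z)v_\infty$. This limit has rank $r$, because $u^*u\geq(1-5\varepsilon)^2I$. Its image is therefore $\im Q_0(z)$, and $Q(x_i)\to Q_0(z)$, which proves the claim.

Thus $Q$ is a regulous projector. The inequality $\|Q-P\|\leq1/2$ persists on $X^+$, and hence $\eta$ is isomorphic to $\xi_Q^+$.
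\end{proof}

\section{Cohomology at infinity}

We use sheaf cohomology \cite{Bre}, with coefficients in $\Z$ unless otherwise indicated. Cohomology relative to a closed subset is that of the coefficient sheaf extended by zero from the complement. We begin with the case of normal crossings.

\begin{notation}\label{nc}
Let $M$ be a compact nonsingular affine real algebraic variety of pure dimension $d$. Let $D\subset M$ be Zariski closed and let $\bar E\subset M$ be closed. Assume that near each point of $M$ there are regular local coordinates $t_1,\dots,t_d$, centered at that point, in which
$$D=\sZ(t_1\cdots t_s)\quad\text{and}\quad\bar E=\sZ(t_{s+1}\cdots t_l)$$
for some $0\leq s\leq l\leq d$. Clearing denominators, we may take the $t_\nu$ to be regular on all of $M$. Put $Y=M\setminus D$ and $E=\bar E\setminus D$. Let $j\colon Y\to M$ and $i\colon Y\to Y^+$ be the inclusions, and let $\kappa=j^+\colon Y^+\to M$. Note that $\kappa(E^+)\subset\bar E$. Consider the sheaves
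$$\sS_M=j_*\Z/\Z\text{ on }M\quad\text{and}\quad\sS=i_*\Z/\Z\text{ on }Y^+,$$
and the natural homomorphism $\kappa^*\colon\sS_M\to\kappa_*\sS$.
\end{notation}

The next lemma says that, on $Y^+$, sections of $\sS_M$ can be multiplied by the sign of a regular function. It will take the place of a partition of unity.

\begin{lemma}\label{operators}
To each regular function $u$ on $M$ one can assign a homomorphism of sheaves $T_u\colon\sS_M\to\kappa_*\sS$ so that the following conditions hold:
\begin{enumerate}
\item $T_1=2^d\kappa^*$.
\item If $w$ is regular on $M$, then $T_{wu}=\sgn(w)\,T_u$ over $M\setminus\sZ(w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sC$ denote the sheaf of continuous real-valued functions. Since $Y$ is dense in $Y^+$, we may regard $\sS$ as a subsheaf of $i_*\sC_Y/\sC_{Y^+}$.

Let $O\subset M$ be open, and let $t$ be a regular function on $M$ without zeros on $O\cap Y$. We claim that the map $(u:t)\colon O\cap Y\to\mathbb{P}^1(\R)$ extends continuously to $\kappa^{-1}(O)$. Let $C\subset O$ be compact and semialgebraic. Applying Lemma \ref{minorant} to a closed embedding of $Y$, we get a positive regular function $\delta$ on $Y$ with $\delta<t^2$ on $C\cap Y$. For $\varepsilon>0$, the functions
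$$\frac{ut}{u^2+t^2+\varepsilon\delta},\qquad\frac{t^2}{u^2+t^2+\varepsilon\delta}$$
belong to $\sB(Y)$, and they converge uniformly on $C\cap Y$ as $\varepsilon\to0$. Their limits are the coordinates of $(u:t)$ under an embedding of $\mathbb{P}^1(\R)$ in $\R^2$. Hence $(u:t)$ extends to the closure of $C\cap Y$ in $Y^+$. This closure contains $\kappa^{-1}(\operatorname{int}C)$, which proves the claim.

By the claim, the function $\frac1\pi\arctan(u/t)$, taken modulo $\Z$, extends continuously to $\kappa^{-1}(O)$. Locally on $\kappa^{-1}(O)$, it therefore differs from a continuous function on $Y^+$ by an integer-valued function on $Y$. Its class in $i_*\sC_Y/\sC_{Y^+}$ is thus a section of $\sS$ over $\kappa^{-1}(O)$, which we denote by $[u,t]$. These sections obey three rules.
\begin{enumerate}[label=\upshape(\roman*)]
\item $[u,1]=0$.
\item $2[1,t]$ is the class of $\sgn t$.
\item Multiplying $u/t$ by a nowhere zero continuous function $w$ on $O$ multiplies $[u,t]$ by $\sgn w$.
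\end{enumerate}
Rule (i) is clear, and (ii) follows from $\arctan(1/t)=\frac\pi2\sgn t-\arctan t$. Rule (iii) holds because $\arctan(wy)-\sgn(w)\arctan y$ extends to a continuous function of $(w,y)\in(\R\setminus\{0\})\times\mathbb{P}^1(\R)$.

Now take coordinates at $x\in M$ as in Notation \ref{nc}. For $I\subset\{1,\dots,s\}$, put $t_I=\prod_{\nu\in I}t_\nu$. A germ $f\in(j_*\Z)_x$ is an integer-valued function of the signs of $t_1,\dots,t_s$. Hence there is a unique expansion
$$2^df=\sum_Ia_I\sgn t_I,\qquad a_I\in\Z.$$
We set $T_u(f)=\sum_I2a_I[u,t_I]$. The functions $t_1,\dots,t_s$ are determined by $D$ up to order and nowhere zero smooth factors. By (iii), $T_u(f)$ does not depend on their choice.

At a point $x'$ near $x$, let $J$ be the set of indices $\nu\leq s$ with $t_\nu(x')=0$. Near $x'$ we have $t_I=wt_{I\cap J}$ with $w$ nowhere zero. Passing from $t_I$ to $t_{I\cap J}$ multiplies both $\sgn t_I$ and $[u,t_I]$ by $\sgn w$. The definition at $x$ is therefore compatible with the one at $x'$, and $T_u$ is a homomorphism of sheaves. By (i), it factors through $\sS_M$. Conditions (1) and (2) follow from (ii) and (iii).
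\end{proof}

\begin{prop}\label{nccoh}
With Notation \ref{nc}, put $e=2d+1$.
\begin{enumerate}
\item If $p\geq1$ and $c\in H^p(Y,E)$, then $2^ec$ is the restriction of a class in $H^p(Y^+,E^+)$.
\item If $p\geq2$ and $c\in H^p(M,\bar E)$ restricts to zero in $H^p(Y,E)$, then $2^e\kappa^*c=0$ in $H^p(Y^+,E^+)$.
\end{enumerate}
\end{prop}

\begin{proof}
We first show that, for $q\geq1$, the integer $2^e$ annihilates the homomorphism
\begin{equation}\label{killed}
H^q(M,\bar E;\sS_M)\to H^q(M,\bar E;\kappa_*\sS)\to H^q(Y^+,E^+;\sS).
\end{equation}
A class $c$ in the first group vanishes in a neighborhood of each point of $M$. Take a sufficiently fine triangulation of $M$. For $0\leq\nu\leq d$, let $O_\nu$ be the union of the open stars, in the barycentric subdivision, of the barycenters of the $\nu$-simplices. These stars are disjoint, so $c$ vanishes on $O_\nu$. By the Weierstrass theorem, there are regular functions $u_0,\dots,u_d$ such that $\{u_\nu\geq0\}\subset O_\nu$ and the sets $\{u_\nu>0\}$ cover $M$.

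For $\epsilon\in\{\pm1\}^{d+1}$, put
$$S_\epsilon=\sum_{J\subset\{0,\dots,d\}}\epsilon_JT_{u_J},\qquad\text{where }\epsilon_J=\prod_{\nu\in J}\epsilon_\nu,\quad u_J=\prod_{\nu\in J}u_\nu.$$
Then $\sum_\epsilon S_\epsilon=2^{d+1}T_1=2^e\kappa^*$. At a point where $\epsilon_\nu u_\nu<0$, the terms indexed by $J$ and $J\cup\{\nu\}$, with $\nu\notin J$, cancel by Lemma \ref{operators}(2). So $S_\epsilon$ vanishes outside the closed set
$$C_\epsilon=\{\epsilon_0u_0\geq0,\dots,\epsilon_du_d\geq0\}.$$
It follows that $S_\epsilon$ factors through the direct image of $\sS_M|_{C_\epsilon}$. Hence the map it induces in cohomology factors through restriction to $C_\epsilon$. This set is either empty or contained in some $O_\nu$. Thus every $S_\epsilon$ annihilates $c$, which proves the assertion about \eqref{killed}.

Next we check that restriction is an isomorphism
\begin{equation}\label{restr}
H^p(M,\bar E;j_*\Z)\to H^p(Y,E).
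\end{equation}
Let $O$ be a small coordinate cube centered at $x\in M$. The components of $O\cap Y$ are convex. If $x\notin\bar E$, they miss $E$. If $x\in\bar E$, each of them meets $E$ in a contractible set. Hence the sheaf $\Z_{Y\setminus E}$ has no higher direct images under $j$, and its direct image is $(j_*\Z)_{M\setminus\bar E}$. This gives \eqref{restr}.

The map $\kappa$ induces a homomorphism from the exact sequence
$$H^{p-1}(M,\bar E;\sS_M)\to H^p(M,\bar E)\to H^p(M,\bar E;j_*\Z)\to H^p(M,\bar E;\sS_M)$$
to the exact sequence
$$H^{p-1}(Y^+,E^+;\sS)\to H^p(Y^+,E^+)\to H^p(Y^+,E^+;i_*\Z)\to H^p(Y^+,E^+;\sS).$$
It commutes with restriction to $(Y,E)$. To prove (1), lift $c$ by \eqref{restr} to a class $c'$. Since $2^e$ annihilates \eqref{killed} for $q=p$, the class $2^e\kappa^*c'$ comes from $H^p(Y^+,E^+)$. Its restriction to $(Y,E)$ is $2^ec$. In (2), the class $c$ comes from $H^{p-1}(M,\bar E;\sS_M)$ by \eqref{restr}, and we use \eqref{killed} with $q=p-1$.
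\end{proof}

An abelian group attached to a variety of dimension at most $d$ will be called \textit{small} if it is annihilated by a power of $2$ that depends only on $d$.

\begin{theorem}\label{coh}
Let $X$ be an affine regulous variety. The restriction homomorphism $H^p(X^+)\to H^p(X)$ has small cokernel for $p\geq1$ and small kernel for $p\geq2$.
\end{theorem}

\begin{proof}
We use induction on $d=\dim X$. If $d=0$, then $X^+=X$. Suppose that $d>0$. Let $U$ be the set of points at which the Zariski closure of $X$ is nonsingular of dimension $d$. By \cite[Proposition 2.1]{KZ}, we have $U\subset X$. The set $Z=X\setminus U$ is of the form $X\cap\sZ(g)$, and $\dim Z<d$. By the induction hypothesis and the usual proof of the five lemma, it suffices to prove the same assertions for
\begin{equation}\label{relative}
H^p(X^+,Z^+)\to H^p(X,Z).
\end{equation}

Fix $b$ as in \eqref{limit}. Apply Hironaka's theorem \cite{Hi} to the projective Zariski closure of the image of $U$ in $\R^b$. We get a compact nonsingular variety $M$ containing $U$ as a dense Zariski open subset. By density, the resolution map takes values in $X_b$; we denote it by $\mu\colon M\to X_b$. Since $\mu$ is the identity on the dense subset $U$, we have $\mu^{-1}(U)=U$.

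For $N$ large, $\gamma=\rho^Ng$ is a polynomial in the functions belonging to $b$. Thus $\rho$ and $\gamma$ extend to regular functions on $M$, and $M\setminus U=\sZ(\rho\gamma)$. After further blowups over this set, $\rho\gamma$ is locally a unit times a monomial in regular local coordinates \cite{Hi}. The same is then true of its factor $\rho$. Put
$$D=\sZ(\rho),\qquad Y=M\setminus D=\mu^{-1}(X),\qquad E=Y\setminus U,$$
and let $\bar E$ be the closure of $E$ in $M$. We are in the situation of Notation \ref{nc}.

The restriction $\pi\colon Y\to X$ of $\mu$ is a proper regular map and an isomorphism over $U$. By proper base change and Lemma \ref{excision}, it induces isomorphisms
$$H^p(X,Z)\cong H^p(Y,E)\quad\text{and}\quad H^p(X^+,Z^+)\cong H^p(Y^+,E^+).$$
By Proposition \ref{nccoh}(1), the cokernel of \eqref{relative} is annihilated by $2^{2d+1}$ for $p\geq1$.

Now let $p\geq2$, and let $c$ be in the kernel of \eqref{relative}. Cohomology takes inverse limits of compact pairs to direct limits. We can therefore choose $b$ so that $c$ comes from $H^p(X_b,Z_b)$, where $Z_b$ is the closure of $Z$ in $X_b$. Construct $M$ for this $b$. Since $\mu(\bar E)\subset Z_b$, the image of $c$ in $H^p(Y^+,E^+)$ comes from a class in $H^p(M,\bar E)$, and this class vanishes on $(Y,E)$. Proposition \ref{nccoh}(2) gives $2^{2d+1}c=0$.
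\end{proof}

\section{Comparison with topological vector bundles}

We recall two facts about a compact polyhedron of dimension at most $d$; see \cite[Chapter 9, Section 1]{Hu}. For $r>d$, every class of constant rank $r$ in its Grothendieck group $K_\F$ is represented by a vector bundle. Furthermore, stably isomorphic vector bundles of rank $r>d$ are isomorphic.

\begin{lemma}\label{kplus}
For each $d$ there is an integer $a\geq0$ such that the following conditions hold for every affine regulous variety $X$ of dimension at most $d$:
\begin{enumerate}
\item If $\xi$ is a topological $\F$-vector bundle of constant rank on $X$, then $2^a\xi$ is isomorphic to the restriction of a vector bundle on $X^+$.
\item If two topological $\F$-vector bundles $\eta_1$, $\eta_2$ on $X^+$ have isomorphic restrictions to $X$, then $2^a\eta_1\cong2^a\eta_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a compact semialgebraic deformation retract $X_0$ of $X$, cf.\ \cite[Section 9.3]{BCR}. By Theorem \ref{coh}, the group $H^p(X^+,X_0)$ is small for $p\geq2$.

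Let $h^*$ be the cohomology theory represented by the $0$-connected cover of the $K_\F$-spectrum. On compact polyhedra, $h^0$ is the subgroup of $K_\F$ consisting of the classes whose rank is everywhere zero. By Bott periodicity, each coefficient group $\pi_q=h^{-q}(\mathrm{point})$ is $0$, $\Z/2$ or $\Z$, and $\Z$ occurs only for $q\geq2$.

The pairs $(X_b,X_0)$ are polyhedral of dimension at most $d$. The direct limit of their Atiyah--Hirzebruch spectral sequences shows that $\varinjlim h^n(X_b,X_0)$ has a filtration of length at most $d+1$, whose quotients are subquotients of the groups $H^{q+n}(X^+,X_0;\pi_q)$. For $n=0$ and $n=1$, all these groups are small. Consequently, the homomorphism
$$\varinjlim h^0(X_b)\to h^0(X_0)$$
has small kernel and cokernel. Choose $a$ so that $2^a$ annihilates both and $2^a>d$.

Let $\xi$ have rank $r\geq1$. The class $2^a[\xi|_{X_0}]$ is then the restriction of a class of constant rank $2^ar$ on some $X_b$. The latter is represented by a vector bundle $\theta$. The bundles $\theta$ and $2^a\xi$ are stably isomorphic on $X_0$, hence isomorphic on $X_0$, and hence isomorphic on $X$. This proves (1).

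In (2), the bundles $\eta_1$ and $\eta_2$ are pullbacks of bundles $\theta_1$ and $\theta_2$ on some $X_b$, by \eqref{limit}. These have the same rank function because $X$ is dense in $X_b$. After enlarging $b$, we get $2^a[\theta_1]=2^a[\theta_2]$. On each component of $X_b$ the rank of $2^a\theta_1$ is either $0$ or greater than $d$. Thus $2^a\theta_1\cong2^a\theta_2$.
\end{proof}

The rank of a regulous vector bundle is a regulous function. Up to a power of $2$, this is the only restriction that separates regulous from topological vector bundles.

\begin{theorem}\label{oka}
For each $d$ there is an integer $k\geq0$ such that the following conditions hold for every affine regulous variety $X$ of dimension at most $d$, compact or not:
\begin{enumerate}
\item If $\xi$ is a topological $\F$-vector bundle on $X$ whose rank is a regulous function, then $2^k\xi$ admits a regulous structure.
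\item If two regulous $\F$-vector bundles $\xi$, $\eta$ on $X$ are topologically isomorphic, then $2^k\xi$ and $2^k\eta$ are isomorphic as regulous bundles.
\item If $X$ is a real algebraic variety and two algebraic $\F$-vector bundles $\xi$, $\eta$ on $X$ are topologically isomorphic, then $2^k\xi$ and $2^k\eta$ are algebraically isomorphic.
\end{enumerate}
\end{theorem}

\begin{proof}
We take $k=2a$, with $a$ as in Lemma \ref{kplus}. Condition (2) follows from Lemmas \ref{kplus}(2) and \ref{plusiso}. Condition (3) follows from (2) and Corollary \ref{regiso}.

In (1), the level sets of the rank are regulous subvarieties that are open and closed, so we may assume that the rank is constant. By Lemma \ref{kplus}(1), it suffices to prove that $2^a\eta$ is regulous for every vector bundle $\eta$ of constant rank on $X^+$. We use induction on $n=\dim X\leq d$, starting with the empty variety.

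Triangulate some $X_b$ semialgebraically so that $X$ is a union of open simplices. Let $\sZ(g)$ be the Zariski closure in $\R^m$ of the union of those simplices in $X$ whose dimension is less than $n$. Then $\dim Z<n$, so $2^a\eta|_{Z^+}$ is regulous by the induction hypothesis. The set $U$ is contained in the union of the $n$-simplices, which are disjoint, contractible and open in $X$. Hence $\eta|_U$ is topologically trivial. By Lemma \ref{kplus}(2), applied to $U$, the pullback of $2^a\eta$ to $U^+$ is trivial. Proposition \ref{glue} completes the proof.
\end{proof}

Let $K_{\F\text{-reg}}(X)$ be the Grothendieck group of regulous $\F$-vector bundles on $X$. Following \cite{KK2}, let $K_\F^{\mathrm{(rk)}}(X)$ be the subgroup of $K_\F(X)$ generated by the bundles whose rank is a regulous function. It is finitely generated, since $X$ has the homotopy type of a compact polyhedron. Theorem \ref{oka} therefore yields the following.

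\begin{cor}
For every affine regulous variety $X$, the homomorphism
$$K_{\F\text{\upshape-reg}}(X)\to K_\F^{\mathrm{(rk)}}(X)$$
has small kernel and cokernel, and its cokernel is finite. In particular, it becomes an isomorphism after inverting $2$. \qed
\end{cor}

\begin{cor}\label{finite}
Let $X$ be a nonsingular affine real algebraic variety. Then the kernel of $K_0(\reg(X,\F))\to K_\F(X)$ is a finite $2$-group. A topological $\F$-vector bundle of constant rank greater than $\dim X$ has only finitely many algebraic structures, up to algebraic isomorphism.
\end{cor}

\begin{proof}
By \cite{Hi}, $X$ is a dense Zariski open subset of a compact nonsingular variety $M$. The ring $\reg(X,\F)$ is a central localization of $\reg(M,\F)$, which is Noetherian of finite global dimension. Hence $K_0(\reg(M,\F))\to K_0(\reg(X,\F))$ is surjective. The first group embeds in $K_\F(M)$ by Lemma \ref{plusiso} and Corollary \ref{regiso}, since $M^+=M$. Thus $K_0(\reg(X,\F))$ is finitely generated, and the first assertion follows from Theorem \ref{oka}(3).

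By Bass's cancellation theorem \cite[Chapter IV, Section 3]{Ba}, stably isomorphic projective $\reg(X,\F)$-modules of rank greater than $\dim X$ are isomorphic. This gives the second assertion.
\end{proof}

\begin{remark}
The power of $2$ cannot be omitted from any part of Theorem \ref{oka}. For (1), see \cite[Example 7.10]{KK}. For (2) and (3), let $\mathbb{S}^1\subset\R^2$ be the unit circle. Consider the function $f(x,y)=2x_2-y_2$ on $M=\mathbb{S}^1\times\mathbb{S}^1$. Its zero set $C$ is a nonsingular curve. It is irreducible, because $1-y_2^2/4$ is not a square in the function field of the circle. Let $\lambda$ be the pullback of the algebraic M\"obius line bundle under the first projection, and put $X=M\setminus C$.

Neither component of $X$ projects onto the first circle, so $\lambda|_X$ is topologically trivial. If it were algebraically trivial, then $\lambda$ would have an algebraic section with all its zeros on $C$. Dividing by a power of $f$, we would get a section with finitely many zeros. This is impossible, since $\lambda$ is nontrivial on every circle $\mathbb{S}^1\times\{y\}$. By Corollary \ref{regiso}, $\lambda|_X$ is not trivial as a regulous bundle either.

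We have not determined the best value of $k$. Nor do we know whether the finiteness in Corollary \ref{finite} holds in all ranks or for singular varieties.
\end{remark}

\end{document}
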